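# A short proof of the McDiarmid–Steger–Welsh conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chapuy and Perarnau proved that a uniformly random graph from a bridge-addable class on $n$ vertices is connected with probability at least $e^{-1/2}-o(1)$. We give a short elementary proof, consisting of one double count with explicit weights. It gives the error term $O(1/n)$. In a separate section we use the same weights to prove the exact form of the conjecture: for every $n$, the class of all forests minimises the probability of being connected.

## 1. Introduction

A set $\mathcal G$ of graphs on $[n]=\{1,\dots,n\}$ is *bridge-addable* if $G+uv\in\mathcal G$ whenever $G\in\mathcal G$ and $u,v$ lie in different components of $G$. Throughout, $\mathcal G$ is nonempty and bridge-addable, and $G_n$ is a uniformly random member of $\mathcal G$. We write $\mathcal G_k$ for the set of members with exactly $k$ components, and $N_k=|\mathcal G_k|$. Note that $N_1>0$.

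### Previous results

McDiarmid, Steger and Welsh [10] proved that $G_n$ is connected with probability at least $e^{-1}$. They conjectured [11] the bound $e^{-1/2}-o(1)$, which forests attain by a theorem of Rényi [13]. Balister, Bollobás and Gerke [2] obtained the asymptotic constant $e^{-0.7983}$, and Norin [12] obtained $e^{-2/3}$.

For classes that are also closed under deleting bridges, the conjecture was proved by Addario-Berry, McDiarmid and Reed [1] and by Kang and Panagiotou [7]. McDiarmid [9] gave a simpler proof of that case.

Chapuy and Perarnau [6] proved the full conjecture, and to my knowledge theirs is the only previous proof. It sorts graphs into boxes according to their pendant-tree statistics and double counts within each box. It then solves an optimisation problem for partition functions of trees, using a dissymmetry inequality and compactness. It gives no explicit rate of convergence.

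A stronger conjecture says that forests are extremal for every $n$ (see [3, Conjecture 1.2], [1, Conjecture 5.1] and [9, Conjecture 1.2]). I know of no previous proof of it.

### What is new

The main contribution is a short proof of the following quantitative form of the Chapuy–Perarnau theorem.

**Theorem 1.** *For every $k\ge1$,*
$$N_{k+1}\le \frac{n+5k}{2kn}\,N_k. \tag{1}$$
*Consequently, for $n\ge3$,*
$$\Pr(G_n\text{ is connected})\ \ge\ \Bigl(1-\frac5{2n}\Bigr)^{1+n/5}=e^{-1/2}-O(1/n).$$
*In particular, for every $\epsilon>0$ there is an $n_0$, independent of $\mathcal G$, such that this probability is at least $(1-\epsilon)e^{-1/2}$ for all $n\ge n_0$.*

The whole proof is in Section 2 and relies on no outside result. It needs no local statistics, tree enumeration, optimisation or compactness, and it treats all $k$ at once.

Section 3, which is not needed for Theorem 1, proves the stronger conjecture. Let $\mathcal F_k$ be the set of all forests on $[n]$ with $k$ components, and let $f_k=|\mathcal F_k|$.

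**Theorem 2.** *For all $1\le k\le n$ we have $N_k/N_1\le f_k/f_1$. Hence $G_n$ is at least as likely to be connected as a uniformly random forest on $[n]$.*

### Credit for ideas

The reduction to forests and the strategy of weighted double counting come from [2], and are also used in [12]. The new ingredient is the choice of weights.

Their recursive product form resembles the leaf-growth rules of Luczak and Winkler [8], made explicit for binary trees by Caraceni and Stauffer [5]. When the root has two large branches of relative sizes $x$ and $1-x$, our rule gives the first a share of about $x^2(3-2x)$ of the total weight. The same function governs the leaf-growth measure studied in [4].

## 2. Proof of Theorem 1

### 2.1. The weights

Write $|T|$ for the number of vertices of a tree $T$. If $T$ has root $\rho$, its *branches* are the components $T_1,\dots,T_d$ of $T-\rho$, each rooted at its vertex adjacent to $\rho$. Put $t_i=|T_i|$. Define positive vertex weights recursively by $\mu_T(\rho)=1$ and
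$$\mu_T(v)=\Bigl(1+\frac2{t_i}+2\sum_{j\ne i}\frac{t_j}{t_i+t_j}\Bigr)\,\mu_{T_i}(v)\qquad\text{for }v\in T_i.$$
For example, a three-vertex path has weights $1,2,6$ when rooted at an end, and $4,1,4$ when rooted at its middle.

For disjoint trees $A,B$ and vertices $u\in A$, $v\in B$, let $A+uv+B$ be the tree obtained by adding the edge $uv$.

**Lemma 3.**

(a) *Every rooted tree $T$ satisfies $\sum_{v\in T}\mu_T(v)=|T|^2$.*

(b) *Let $A,B$ be disjoint trees with $a$ and $b$ vertices. Fix a root $\rho$ of $B$, and root each tree $A+uv+B$ at $\rho$. Then*
$$\sum_{u\in A,\ v\in B}\mu_{A+uv+B}(u)=b(a+2b).$$

*Proof.* We use induction on $|T|$ in (a) and on $b$ in (b). The base cases are the computations below with no branches.

(a) By induction, the sum equals
$$1+\sum_i(t_i^2+2t_i)+2\sum_{i<j}\frac{t_i^2t_j+t_j^2t_i}{t_i+t_j}=\Bigl(1+\sum_it_i\Bigr)^2=|T|^2.$$

(b) Let $B$ have branches $B_i$, of sizes $s_i$. If $v=\rho$, then $A$ becomes a new branch, with root $u$. These $a$ terms contribute
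$$a+2+\sum_i\frac{2as_i}{a+s_i}.$$
If $v\in B_i$, then $B_i$ is replaced by the branch $A+uv+B_i$, of size $a+s_i$. By induction, these terms contribute
$$s_i(a+2s_i)\Bigl(1+\frac2{a+s_i}+2\sum_{j\ne i}\frac{s_j}{a+s_i+s_j}\Bigr).$$
When we add all contributions, the fractions combine in pairs:
$$\frac{2as_i+2s_i(a+2s_i)}{a+s_i}=4s_i,\qquad
\frac{2s_is_j(a+2s_i)+2s_is_j(a+2s_j)}{a+s_i+s_j}=4s_is_j.$$
Since $b=1+\sum_i s_i$, the total is
$$a+2+\sum_i(as_i+2s_i^2+4s_i)+4\sum_{i<j}s_is_j=ab+2b^2.\qquad\square$$

We now average over the root. Let $T$ be an unrooted tree with $m$ vertices. For an edge $e$ and a vertex $\rho$, let $e^\rho$ be the end of $e$ farther from $\rho$. Define
$$w_T(e)=\frac12+\frac1{2m}\sum_{\rho\in T}\mu_{(T,\rho)}(e^\rho)>0,$$
where $(T,\rho)$ is $T$ rooted at $\rho$.

For fixed $\rho$, the map $e\mapsto e^\rho$ is a bijection from the edges to the non-root vertices. So Lemma 3(a) gives
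$$\sum_{e\in E(T)}w_T(e)=\frac{m-1}2+\frac{m^2-1}2=\frac{m^2+m-2}2. \tag{2}$$
For disjoint trees $A,B$ with $a$ and $b$ vertices, apply Lemma 3(b) to each of the $b$ roots in $B$, and symmetrically to each of the $a$ roots in $A$. This gives
$$\sum_{u\in A,\ v\in B}w_{A+uv+B}(uv)=\frac{ab}2+\frac{b^2(a+2b)+a^2(b+2a)}{2(a+b)}=a^2+b^2. \tag{3}$$

### 2.2. Reduction to forests

This step is from [2]. Partition $\mathcal G$ according to the set $C$ of edges that lie on cycles. Adding a bridge does not change $C$, so each part is bridge-addable.

For each part, fix a maximal acyclic subset $C'\subseteq C$, and delete $C\setminus C'$ from every graph in the part. This map is injective, produces forests, preserves the vertex sets of components, and commutes with adding bridges. Its image is therefore a bridge-addable class of forests with the same numbers $N_k$ as the part.

Inequality (1) is linear in these numbers, so it can be summed over the parts. We may thus assume that $\mathcal G$ consists of forests.

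### 2.3. The double count

Suppose we are given weights $W(G,e)\ge0$ for $G\in\mathcal F_k$ and $e\in E(G)$. For $G\in\mathcal F_k$ and $F\in\mathcal F_{k+1}$, put
$$\operatorname{out}(G)=\sum_{e\in E(G)}W(G,e),\qquad \operatorname{in}(F)=\sum_e W(F+e,e),$$
where the second sum is over all pairs $e$ of vertices in different components of $F$. Then
$$\sum_{F\in\mathcal G_{k+1}}\operatorname{in}(F)\ \le\ \sum_{G\in\mathcal G_k}\operatorname{out}(G). \tag{4}$$
Indeed, the pairs $(F+e,e)$ counted on the left are distinct, and by bridge-addability each is also counted on the right.

Take
$$W(G,e)=\frac{w_T(e)+2}{|T|},$$
where $T$ is the component of $G$ containing $e$.

By (2), a component with $m$ vertices contributes $(m^2+5m-6)/(2m)\le(m+5)/2$ to $\operatorname{out}(G)$. Hence $\operatorname{out}(G)\le(n+5k)/2$.

By (3), a pair of components of sizes $a,b$ contributes $(a^2+b^2+2ab)/(a+b)=a+b$ to $\operatorname{in}(F)$. Each component of $F$ belongs to $k$ pairs, so $\operatorname{in}(F)=kn$.

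Thus (4) gives $knN_{k+1}\le\frac12(n+5k)N_k$, which is (1).

Iterating (1) gives $N_{j+1}\le p_jN_1$ for all $j\ge0$, where
$$p_j=\prod_{i=1}^j\frac{n+5i}{2in}=\binom{n/5+j}{j}\Bigl(\frac5{2n}\Bigr)^j.$$
For $n\ge3$, the binomial series yields
$$\frac{|\mathcal G|}{N_1}\le\sum_{j\ge0}p_j=\Bigl(1-\frac5{2n}\Bigr)^{-1-n/5}.$$
This proves Theorem 1. $\square$

**Remark.** The Poisson extension proved in [6] also follows. By (1), the ratio $N_{j+1}/p_j$ is nonincreasing in $j$. Hence, for $n\ge3$,
$$\Pr(G_n\text{ has at most }k+1\text{ components})\ \ge\ \frac{p_0+\dots+p_k}{\sum_{j\ge0}p_j}.$$
The right side does not depend on $\mathcal G$. As $n\to\infty$ we have $p_j\to2^{-j}/j!$, and the denominator tends to $e^{1/2}$. So for fixed $k$ the right side tends to $\Pr(\mathrm{Poisson}(1/2)\le k)$.

## 3. The exact bound: proof of Theorem 2

The inequality $f_1N_k\le f_kN_1$ is linear in the $N_j$, so by Section 2.2 we may again assume that $\mathcal G$ consists of forests. For a real function $h$ on $\mathcal F_k$, define
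$$\Delta_k(h)=\frac{N_1}{f_1}\sum_{G\in\mathcal F_k}h(G)-\sum_{G\in\mathcal G_k}h(G).$$
This is linear in $h$, and our goal is to show $\Delta_k(1)\ge0$.

For the class of all forests, (4) is an equality. Therefore every choice of nonnegative weights satisfies
$$\Delta_{k+1}(\operatorname{in})\ge\Delta_k(\operatorname{out}). \tag{5}$$

Let $q(G)$ be the sum of the squares of the component sizes of $G$. For a constant $\lambda\ge0$, consider the weights $W(G,e)=w_T(e)+\lambda$, where $T$ is again the component containing $e$. By (2) and (3),
$$\operatorname{in}=kq+\frac\lambda2(n^2-q),\qquad \operatorname{out}=\frac{q+n-2k}2+\lambda(n-k). \tag{6}$$

### 3.1. From $k$ to $k+1$ when $k\le n/2$

We have $\Delta_1(1)=\Delta_1(q)=0$, since $q=n^2$ on trees. Suppose that $k\le n/2$ and that $\Delta_k(1)$ and $\Delta_k(q)$ are nonnegative.

In (6), the function $\operatorname{out}$ is a nonnegative combination of $1$ and $q$. So (5) gives $\Delta_{k+1}(\operatorname{in})\ge0$. Taking $\lambda=0$ gives $\Delta_{k+1}(q)\ge0$, and taking $\lambda=2k$ gives $\Delta_{k+1}(1)\ge0$.

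By induction, $\Delta_k(1)\ge0$ for all $k\le\lfloor n/2\rfloor+1$.

### 3.2. From $k$ to $k+1$ when $n/2<k<n$

We construct positive weights for which both $\operatorname{in}$ and $\operatorname{out}$ are constant. By (5), $\Delta_k(1)\ge0$ then implies $\Delta_{k+1}(1)\ge0$, which completes the induction.

Let $G\in\mathcal F_k$ have components $T_1,\dots,T_k$, of sizes $x_1,\dots,x_k$. Let $\sigma_r$ be the $r$th elementary symmetric polynomial in these sizes. Superscripts indicate omitted variables, so $\sigma_r^{ij}$ omits $x_i$ and $x_j$.

We will choose constants $c_0,\dots,c_{k-2}\in[0,1]$ depending only on $n$ and $k$. Given these, put
$$\varphi_{ij}=2\sum_{r=0}^{k-2}\frac{c_r\,r!}{n^{r+1}}\,\sigma_r^{ij}.$$
For $e\in E(T_i)$, define
$$W(G,e)=w_{T_i}(e)+2k+\sum_{j\ne i}\varphi_{ij}\bigl(x_j\,w_{T_i}(e)-x_i\bigr). \tag{7}$$
These are the weights used in (6) with $\lambda=2k$, plus a correction.

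**The weights are positive.** Since $r!\,\sigma_r^{ij}\le(n-x_i-x_j)^r$, summing a geometric series gives
$$0\le\varphi_{ij}\le \frac2{x_i+x_j}.$$
Each of the $k-1$ correction terms in (7) is therefore at least $-2$, so $W>0$.

**The function $\operatorname{in}$ is constant.** Let $F\in\mathcal F_{k+1}$. A correction term in $\operatorname{in}(F)$ involves two components being joined, of sizes $x,y$, and a third component, of size $z$. By (3), its sum over the joining edges is
$$\varphi\cdot\bigl(z(x^2+y^2)-xy(x+y)\bigr),$$
where $\varphi$ depends only on the sizes of the other $k-2$ components. For a fixed triple of components, the three choices of the third component give terms that sum to zero. So the correction contributes nothing, and $\operatorname{in}=kn^2$ by (6).

**The function $\operatorname{out}$ can be made constant.** By (2), the correction adds $\frac12\sum_{i<j}\varphi_{ij}R_{ij}$ to $\operatorname{out}(G)$, where
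$$R_{ij}=x_ix_j(x_i+x_j)+2x_ix_j-2(x_i^2+x_j^2).$$
Since $q=n^2-2\sigma_2$, we obtain
$$\operatorname{out}=\text{const}-\sigma_2+\sum_{r=0}^{k-2}\frac{c_r\,r!}{n^{r+1}}\,S_r,\qquad S_r=\sum_{i<j}\sigma_r^{ij}R_{ij}. \tag{8}$$

To compute $S_r$, put
$$M_r=\sum_i x_i^2\sigma_r^i=n\sigma_{r+1}-(r+2)\sigma_{r+2}.$$
Counting how often each monomial occurs in the three parts of $S_r$ gives
$$\begin{aligned}
S_r&=(r+1)M_{r+1}+(r+1)(r+2)\sigma_{r+2}-2(k-1-r)M_r\\
&=-2(k-1-r)n\,\sigma_{r+1}+D_r\,\sigma_{r+2}-(r+1)(r+3)\,\sigma_{r+3},
\end{aligned}$$
where $D_r=(r+1)n+(r+2)(2k-1-r)$.

We have $\sigma_1=n$ and $\sigma_{k+1}=0$. It therefore suffices to make the coefficients of $\sigma_2,\dots,\sigma_k$ in (8) vanish. For $0\le r\le k-2$, the coefficient of $\sigma_{r+2}$ is
$$\frac{r!}{n^{r+1}}\bigl(D_rc_r-P_rc_{r-1}-Q_rc_{r+1}\bigr),$$
where
$$P_r=(r+2)n,\qquad Q_r=2(r+1)(k-2-r).$$
Here we set $c_{k-1}=0$ and $c_{-1}=\frac12$. The latter value accounts for the term $-\sigma_2$ in (8).

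The numbers $P_r$ and $Q_r$ are nonnegative, and because $2k>n$,
$$D_r-P_r-Q_r=2k-n+(r+1)(r+2)>0.$$
Hence the map
$$(c_r)_{r=0}^{k-2}\ \longmapsto\ \Bigl(\frac{P_rc_{r-1}+Q_rc_{r+1}}{D_r}\Bigr)_{r=0}^{k-2}$$
sends $[0,1]^{k-1}$ into itself and is a contraction in the maximum norm. At its fixed point all the coefficients above vanish, so $\operatorname{out}$ is constant.

This completes the induction and proves $N_k/N_1\le f_k/f_1$ for all $k$. Summing over $k$ gives
$$\Pr(G_n\text{ is connected})=\frac{N_1}{\sum_kN_k}\ \ge\ \frac{f_1}{\sum_kf_k}.\qquad\square$$
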